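# Optimal Confidence Intervals for Low-Dimensional Parameters in Sparse Linear Models with Arbitrary Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how accurately a coefficient, or any linear combination of coefficients, can be inferred in a sparse Gaussian linear model with a given deterministic design. No condition is placed on the design matrix. Up to factors logarithmic in the sample size, in both length and sparsity, the minimax length of a confidence interval equals a modulus of continuity in which pairs of points are replaced by priors satisfying a Poincaré inequality after Gaussian smoothing. We use this to find the worst-case cost of one-step bias correction. The best guarantee obtainable from a convex noise event is always within a factor $n^{1/6}$ of the optimum, up to such logarithms. On some designs this loss is incurred, and the debiased Lasso incurs it for every choice of score vector.

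## 1. Introduction

Confidence intervals for individual effects in regressions with many variables are now in routine use. Most descend from the low-dimensional projection estimator (LDPE) of Zhang and Zhang [ZZ14] and the related proposals in [vdGBRD14, JM14]. These methods start from a sparse estimate and add one linear function of its residual. They need no lower bound on the nonzero coefficients. They do need a regular design, usually through a compatibility or restricted eigenvalue condition, which is hard to check and fails under strong collinearity.

The theory in [ZZ14] concerns a deterministic design, and it raises two basic questions. What is the shortest valid interval for the design at hand? Can a one-step correction always attain it?

Sharp answers are known for special designs. Well-conditioned random designs are treated in [CG17, JM18, BZ22, XH26], orthogonal designs in [CCT17, XH25], and a location parameter with sparse shifts in [KG24]. Intervals and computable risk bounds without design assumptions are given in [Mei15, JN26], but these are upper bounds. For a convex parameter space, the theory of [DL91, Don94] covers every design: the minimax length is a two-point modulus of continuity, attained up to a constant by an affine estimator. See [AKK20] for its use in regression. Sparse vectors form only a union of convex sets. The general bounds for such unions [CL04] leave a gap of order $\sqrt{s\log p}$, which can be as large as the gap between root-$n$ accuracy and inconsistency.

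We answer both questions for all designs, up to logarithms. Call a random coefficient vector $h$ a *cloud* if $Xh$ plus standard Gaussian noise has Poincaré constant at most 2. Theorem 1 shows that the minimax length is governed by the largest average effect of a sparse cloud whose average signal is below the noise level. No distance between mixture distributions enters this quantity, and its only moment constraint is on the mean. The logarithmic factors depend on $n$ alone.

The second question has a negative answer with a sharp exponent. Theorem 3 shows that arguments based on a convex noise event, which include the usual analysis of debiasing, need lose no more than a factor $\{n\wedge s\log p\}^{1/6}$. Theorem 4 shows that the exponent $1/6$ is attained, and that a polynomial loss occurs already with $p\le n$.

The main tool is Theorem 2. For any finitely supported prior, it constructs a statistic of one Gaussian observation of polylogarithmic precision, given which the posterior is close to a cloud. Stochastic localization [Eld20, EM22] conditions on the whole observation and controls the average posterior covariance. We discard most of the observation and control all smooth functions at once.

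Several ingredients are borrowed. Our potential function is the information bottleneck [TPB99], in the convex envelope form of [AGKN13]; see [KO24] for related links between data processing and Poincaré inequalities. We control data reuse by mutual information, as in [RZ16]. The lower bound combines moment matching, in the tradition of [LNS99], with the iterated Stein kernels of [CFP19, Fat21].

## 2. Methodology

Consider the model
$$y=X\beta+\varepsilon,\qquad \varepsilon\sim N(0,\sigma^2I_n),\qquad \beta\in\mathscr B_s=\{b\in\mathbb R^p:\|b\|_0\le s\},$$
where $X$ is an arbitrary fixed $n\times p$ matrix and $n\ge2$. The target is $L=a^T\beta$ for a given $a\ne0$. All lengths below are proportional to $\sigma$, so we set $\sigma=1$ unless stated otherwise. Estimators may be randomized. Define
$$R(s)=\inf_T\sup_{\beta\in\mathscr B_s}\{E(T-L)^2\}^{1/2},$$
and let $r_\alpha(s)$ be the infimum of the $r$ for which some interval $T\pm r$ has coverage at least $1-\alpha$ on $\mathscr B_s$.

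We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, and $\gamma$ for $N(0,I_n)$. The letter $Z$, with or without a subscript, denotes a vector with law $\gamma$, independent of everything else unless stated otherwise. Relative entropy is $D(\cdot\|\cdot)$ and mutual information is $I(\cdot\,;\cdot)$. The letters $c,C$ denote positive numerical constants.

### 2.1. Bias correction and convex noise events

A *one-step estimator* has the form
$$T=a^T\widehat\beta+z^T(y-X\widehat\beta),\tag{1}$$
with a score vector $z$ not depending on $y$. Its error is usually bounded on an event on which $\|X^T\varepsilon\|_\infty$ and $|z^T\varepsilon|$ are small. More generally, call $\mathscr C\subset\mathbb R^n$ *admissible* if it is closed, convex and symmetric, with $\gamma(\mathscr C)\ge0.95$. Put
$$\ell(s)=\inf_{\mathscr C\text{ admissible}}\ \sup\{a^Th:\ h\in\mathscr B_{2s},\ Xh\in\mathscr C\}.$$

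This is the best error bound that can be guaranteed on an admissible event. The inner supremum is achieved as a bound by the midpoint of the range of $a^Tb$ over $\{b\in\mathscr B_s:y-Xb\in\mathscr C\}$. Conversely, let $h=b-b'$ with $b,b'\in\mathscr B_s$ and $Xh\in\mathscr C$. Then $y=X(b+b')$ is compatible with both $2b$ and $2b'$, so no bound below $a^Th$ is possible.

### 2.2. Clouds and the Poincaré modulus

The Poincaré constant $C_P(V)$ of a random vector $V$ is the least $K$ such that $\operatorname{Var}f(V)\le KE\|\nabla f(V)\|^2$ for all smooth square integrable $f$. A random vector $h\in\mathbb R^p$ with finitely many values, or its law, is a *cloud* if $C_P(Xh+Z)\le2$.

Pure noise has $C_P(Z)=1$. A cloud may have $\|Xh\|$ far above the noise level, but every 1-Lipschitz statistic of its noisy signal has variance at most 2. The *Poincaré modulus* is
$$\omega(s)=\sup\{E\,a^Th:\ h\text{ is a cloud in }\mathscr B_s,\ \|E\,Xh\|\le1\}.\tag{2}$$
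Nonrandom $h$ give the classical modulus. Over a convex class the two would coincide, since $h$ could be replaced by its mean.

### 2.3. Selective conditioning

Let $\beta$ have a finitely supported law $\nu$, and put $Y_v=X\beta+\sqrt v\,Z$. A *label* is a random variable $A$ with finitely many values, jointly distributed with $\beta$, such that $(A,\beta)$ is independent of this $Z$. Write $\nu_A$ for the law of $\beta$ given $A$, and define
$$J_{v,\rho}(A)=I(A;Y_v)-\rho I(A;\beta),\qquad \Delta_{v,\rho}(\nu)=\max_AJ_{v,\rho}(A)\ge0.$$
A label with positive $J_{v,\rho}$ is a feature of $\beta$ of which a noisy observation reveals more than a fraction $\rho$. For an integer $N\ge1$ and $0\le k\le N$, put
$$v_k=\frac{N+k}{2N},\qquad \rho_k=\frac{k}{4N},\qquad \Delta_k=\Delta_{v_k,\rho_k}.$$
The procedure in Table 1 repeatedly estimates such a feature and conditions on the estimate.

**Table 1.** Selective conditioning.

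| Stage | Operation |
|---|---|
| Input | A prior $\nu$ and an observation $X\beta+Z/(3N^{3/2})$. |
| Splitting | Generate conditionally independent observations of $X\beta$: $W_0$ with noise variance $1$, and $W_1,\dots,W_N$ with noise variance $1/(8N^2)$. |
| Step $0$ | Round $W_0$ to the nearest $A_0\in\mathbb Z^n$. Let $\nu_0$ be the law of $\beta$ given $A_0$. |
| Step $k\le N$ | If $\Delta_k(\nu_{k-1})\le\Delta_{k-1}(\nu_{k-1})/2$, let $A_k$ be constant. Otherwise take a label $A$ attaining $\Delta_k(\nu_{k-1})$, and draw $A_k$ from the law of $A$ given $W_k$ under the prior $\nu_{k-1}$. Set $\nu_k=(\nu_{k-1})_{A_k}$. |
| Output | $\nu_N$, the law of $\beta$ given $(A_0,\dots,A_N)$. |

The splitting is possible by sufficiency, because its total precision is $1+8N^3\le9N^3$. It is essential that $W_k$ is discarded once $A_k$ has been drawn.

### 2.4. Confidence intervals

We shall show that $\nu_N$ is close to a cloud, and that $L$ varies by $O(\omega(2s))$ within any cloud in $\mathscr B_s$. This gives a short interval for each prior, and the minimax theorem then gives one that is valid at every $\beta\in\mathscr B_s$. The next proposition shows that the choice of criterion is immaterial, and that an upper bound on $\sigma$ suffices.

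**Proposition 1.** *Let $0<\alpha\le1/4$.*

*(i) We have $cR(s)\le r_\alpha(s)\le R(s)/\sqrt\alpha$. Some estimator satisfies $P\{|T-L|>CR(s)\sqrt u\}\le e^{-u}$ for all $u\ge1$ and $\beta\in\mathscr B_s$. Every interval with coverage $7/8$ on $\mathscr B_s$ has maximum expected length at least $cR(s)$.*

*(ii) Some interval of length $C_\alpha\sqrt{\log n}\,R(2s)$ has coverage $1-\alpha$ for all $\beta\in\mathscr B_s$ and all $\sigma\le1$.*

## 3. Theoretical Results

We first characterize the minimax length, then state the decomposition behind it, and finally compare the optimum with bias correction. Proofs are in the Appendix.

### 3.1. Minimax length, arbitrary deterministic design

**Theorem 1.** *Let $m=2\lceil\log_2n\rceil+2$ and $N=\lceil\log_2n\rceil+7$. For every $X$, $a$ and $s$,*
$$\omega(s)\le129\,m^{5/2}R(ms),\qquad r_{1/4}(s)\le288\,N^{3/2}\omega(2s).\tag{3}$$
*Consequently,*
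$$\frac{c\,\omega(\lfloor s/m\rfloor)}{(\log n)^{5/2}}\ \le\ R(s)\ \le\ C(\log n)^{3/2}\,\omega(2s).$$

Up to logarithms there is thus only one obstruction to inference: a sparse cloud that shifts the target on average while barely shifting the mean response. The two sides of (3) involve different sparsity levels. If $\omega$ grows by a bounded factor whenever the sparsity is doubled, then $R(s)$ and $\omega(s)$ agree up to a power of $\log n$.

**Remark 1.** The proof uses only that $\mathscr B_s$ is closed under scalar multiplication and that $\mathscr B_s+\mathscr B_t\subset\mathscr B_{s+t}$. Theorem 1 therefore holds with the same constants for group sparsity, for matrices or tensors of rank at most $s$, and for combinations of $s$ elements of any dictionary.

**Remark 2.** Some logarithm is unavoidable. Let $y_i=\theta+b_i+\varepsilon_i$ with target $\theta$, and split the indices into $s-1$ equal cells. Put $b_i=-1/4$ at one random index in each cell, $b_i=0$ elsewhere, and $\theta=(s-1)/(4n)$. The signal has independent centered blocks of norm at most $1/4$. By Lemma 1 and tensorization this prior is a cloud, so $\omega(s)\ge(s-1)/(4n)$. For $s\asymp n^{3/4}$, however, the minimax error is of order $s/(n\sqrt{\log n})$ [KG24].

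### 3.2. The posterior after selective conditioning

**Theorem 2.** *For every $X$, every finitely supported prior and every $N\ge1$, there is a cloud $\mu\ll\nu_N$, determined by $(A_0,\dots,A_N)$, such that*
$$E\,d_{TV}(\nu_N,\mu)\le(2n\,2^{-N})^{1/2}.$$

The bound does not depend on the entropy or the diameter of the prior. Precision of order $\log^3n$ is always enough to reduce the prior to a cloud, up to a small error.

### 3.3. The cost of one-step correction

**Theorem 3.** *Let $d=\min\{n,s\log(ep)\}$. For every $X$, $a$ and $s\ge1$,*
$$cR(s)\le\ell(s)\le Cd^{1/6}\omega(2s)\le C'd^{1/6}(\log n)^{5/2}R(2ms).$$

Call an initial estimator *noise suppressing* if it vanishes whenever $y\in2\mathscr C$, for some admissible $\mathscr C$. The Lasso and the Dantzig selector are noise suppressing when the penalty level is at least twice the $0.95$ quantile of $\|X^T\varepsilon\|_\infty/n$. The factor 2 could be replaced by any constant above 1.

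**Theorem 4.** *Let $a=e_1$. There are sequences of designs with $n\to\infty$, sparsity levels $s$, and integers $M$ growing faster than every power of $\log n$, such that*
$$\ell(s)\ge n^{\kappa-o(1)}R(Ms),\qquad 0<R(Ms)<\infty,$$
*in each of the following cases:*

*(i) $\kappa=1/6$;*

*(ii) $\kappa=1/8$ and $p\le n$.*

*On these designs, every estimator (1) with a noise suppressing $\widehat\beta$ has error at least $n^{\kappa-o(1)}R(Ms)$, with probability at least $0.7$, at some $\beta\in\mathscr B_{2s}$.*

Case (i) shows that the exponent in Theorem 3 is sharp. It uses a very large $p$. Case (ii) shows that a polynomial loss does not require a large $\log p$. In both cases the better estimator is valid over a larger class than the one on which the one-step estimator fails. Rescaling columns changes none of these ratios, so the designs may be standardized.

## 4. Examples

We now describe the designs of Theorem 4. Let $M\to\infty$, and put
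$$q=16M,\qquad g=q^{\lceil\log M\rceil},\qquad G=g^2.$$
Then $q=g^{o(1)}$, while $M$ exceeds every power of $\log g$.

There are $G$ units, and unit $i$ has a nuisance vector $b_i\in\mathbb R^B$. For an integer $k$ dividing $B$, we observe
$$w_i=\theta-\mathbf 1^Tb_i/k+\varepsilon_i',\qquad u_i=Qb_i+\varepsilon_i,\qquad Q=I_B-\mathbf 1\mathbf 1^T/B.\tag{4}$$
The target is $\theta$. The contrasts $u_i$ do not measure the bias $\mathbf 1^Tb_i/k$ linearly. When $b_i$ is sparse, however, their length shows whether this bias can be large. The *screening estimator* is the median of the $w_i$ over the units with
$$\|u_i\|^2\le B+\tau,\qquad \tau=10\sqrt{B\log G}.$$

Divide the units into groups of size $q$, and the $B$ coordinates into $k$ equal cells. A *pattern* has $\theta=1/q$ and one active unit in each group. An active $b_i$ has a single entry 1 in each cell. All other entries of $b=(b_1,\dots,b_G)$ are zero.

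*Design (i).* Take $k=g^4$, $B=2Mk$ and $s=1$. The first column is the mean vector in (4) at $\theta=1$, $b=0$. For each pattern there is one further column, the mean vector at $\theta=0$ and the $b$ of that pattern. Here $n=g^{6+o(1)}$.

*Design (ii).* Take $k=g^5$, $B=g^6$ and $s=2kG/q$. The coefficients are $\theta$, the $b_i$, and further vectors $c_i\in\mathbb R^k$. Besides (4), we observe $\Lambda(Hb_i-c_i)$ with standard noise. Here $H$ is a $k\times B$ Cauchy matrix, so any $k$ columns of $(H,-I_k)$ are linearly independent. We choose $\Lambda$ so large that
$$\Lambda\|Hb-c\|\ge4\sqrt{Gk}\,\|(b,c)\|\quad\text{whenever }\|(b,c)\|_0\le k.\tag{5}$$
Patterns are extended by $c_i=Hb_i$. Here $p\le n\asymp g^8$.

In both designs, every pattern corresponds to a vector in $\mathscr B_{2s}$.

## 5. Discussion

For convex classes, optimal inference on a linear functional is described by pairs of points. For sparse classes and arbitrary designs, it is described by clouds. Bias correction can miss the optimum because nonlinear statistics may locate a confounding signal that is still too weak to leave a convex noise event. The largest possible gain from this is $n^{1/6+o(1)}$.

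The results are information theoretic. We do not claim that $\omega(s)$, or the interval of Theorem 1, can be computed efficiently. Gaussian errors and upper bounds on $s$ and $\sigma$ are assumed, and the powers of $\log n$ have not been optimized. When $p$ is polynomial in $n$, our bounds place the worst-case exponent between $1/8$ and $1/6$ but do not determine it.

## 6. Appendix

We use the following standard facts.

**(F1)** In a dominated model, suppose that every finitely supported prior admits an estimator with average probability of $\{|T-L|>r\}$ at most $\alpha$. Then one randomized estimator satisfies this bound at every parameter. This is the minimax theorem for a lower semicontinuous loss on the compact action space $[-\infty,\infty]$ [LC86, Chapter 2].

**(F2)** For probability measures $P$ and $P'$, $E_Pf\le D(P\|P')+\log E_{P'}e^f$.

**(F3)** Any law $P$ can be coupled with $\gamma$ at mean squared distance at most $2D(P\|\gamma)$ [Tal96]. Also, $D(P\|\gamma)\le\frac12E_P\|\nabla\log(dP/d\gamma)\|^2$ [BGL14].

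**(F4)** Poincaré constants are subadditive over independent sums. For independent blocks, the joint constant is the largest of the individual ones. Multiplying a density by a factor in $[1/2,3/2]$ at most triples the constant [BGL14].

**Proof of Proposition 1.** (i) The upper bound on $r_\alpha$ is Chebyshev's inequality.

Let $r>r_{1/4}(s)$. For each $j\ge1$, split $y$ into $j$ independent observations with noise variance $j$. By scaling, each yields an estimate within $r\sqrt j$ of $L$ with probability at least $3/4$. Let $\mathscr I_j$ be the closed interval of half-length $r\sqrt j$ around their median. Hoeffding's inequality gives $P(L\notin\mathscr I_j)\le e^{-j/8}$.

Let $T$ be the midpoint of $\bigcap_{j\ge k}\mathscr I_j$, for the least $k$ making this set nonempty. For any $k$, if $L\in\mathscr I_j$ for all $j\ge k$, then $T\in\mathscr I_k$. Hence
$$P(|T-L|>2r\sqrt k)\le9e^{-k/8}.$$
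This gives the tail bound and $R(s)\le Cr_{1/4}(s)$.

If an interval has coverage $7/8$ and expected length at most $l$, its midpoint is within $4l$ of $L$ with probability at least $3/4$. This gives the last assertion.

(ii) Add standard noise to $y$, so that $\sigma^2\in[1,2]$. At a cost of $\alpha/2$ in total variation, restrict $\sigma^2$ to a grid of $K\le C_\alpha\sqrt n$ values. Fix a finitely supported prior on $(\beta,\sigma)$, let $(\beta',\sigma')$ be a posterior draw, and put $L'=a^T\beta'$. By (F1), it suffices to show $P(|L'-L|>r)\le\alpha/2$ for $r=C_\alpha\sqrt{\log n}\,R(2s)$.

Suppose not. By exchangeability, for some grid values $v,v'$, the event
$$\Omega=\{\sigma^2=v,\ \sigma'^2=v',\ L'-L>r\}$$
has probability $\pi\ge\alpha/(4K^2)$. Take an independent copy of all these variables, marked by tildes. Let $T^*$ be the estimator of part (i) for sparsity $2s$ and noise variance $v+v'$, applied to $y-\tilde y$.

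Given $\sigma^2=v$, $\tilde\sigma'^2=v'$ and $(\beta,\tilde\beta')$, the vector $y-\tilde y$ follows that model with coefficient $\beta-\tilde\beta'$. Given $\sigma'^2=v'$, $\tilde\sigma^2=v$ and $(\beta',\tilde\beta)$, it follows that model with coefficient $\beta'-\tilde\beta$. For large $C_\alpha$, each of the two probabilities of an error above $r$ is below $\pi^2/2$. So at some point of $\Omega\cap\tilde\Omega$, $T^*$ is within $r$ of both $L-\tilde L'$ and $L'-\tilde L$. These numbers differ by more than $2r$, a contradiction. $\square$

Theorem 2 is proved before Theorem 1. We begin with two properties of the potential. On the simplex of priors over a fixed finite set, the function $\Gamma(\nu)=I_\nu(\beta;Y_v)-\rho\,\mathrm{Ent}(\nu)$ is continuous, where $\mathrm{Ent}$ is Shannon entropy. The chain rule gives
$$J_{v,\rho}(A)=\Gamma(\nu)-E\,\Gamma(\nu_A).$$
Thus the maximum defining $\Delta_{v,\rho}$ is attained, by Carathéodory's theorem. Refining $A$ by an optimal label for each of its values gives
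$$E\,\Delta_{v,\rho}(\nu_A)\le\Delta_{v,\rho}(\nu)-J_{v,\rho}(A).\tag{6}$$
In particular, an optimal $A$ has $\Delta_{v,\rho}(\nu_A)=0$ almost surely.

**Lemma 1.** *A finitely supported law $\mu$ is a cloud if $\Delta_{1,1/2}(\mu)=0$, or if $\|X\beta\|\le1/4$ on its support.*

**Proof.** Let $Y=X\beta+Z$. We claim that, in both cases,
$$E\{E(\phi(\beta)\mid Y)\}^2\le\tfrac12E\phi(\beta)^2\quad\text{for all centered }\phi.$$
In the first case, take $A=\pm1$ with $P(A=1\mid\beta)=(1+t\phi(\beta))/2$, and compare the terms of order $t^2$ in $I(A;Y)\le I(A;\beta)/2$. In the second, the squared maximal correlation of $\beta$ and $Y$ is at most their $\chi^2$ information. By convexity, this is at most $Ee^{\|X\beta-X\beta'\|^2}-1\le e^{1/4}-1<1/2$, where $\beta'$ is an independent copy.

Taking adjoints gives $\operatorname{Var}E(f(Y)\mid\beta)\le\frac12\operatorname{Var}f(Y)$. The Gaussian Poincaré inequality then yields
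$$\operatorname{Var}f(Y)\le2E\operatorname{Var}(f(Y)\mid\beta)\le2E\|\nabla f(Y)\|^2.\qquad\square$$

A label cannot be observed. The next lemma shows that a posterior draw of it is almost as informative about a fresh observation.

**Lemma 2.** *Let $A$ be a label, $0<\delta^2\le v$ and $u>0$. Let $W=X\beta+\delta Z_0$, and draw $A'$ from the law of $A$ given $W$. Then*
$$I(A';\beta)\le I(A;\beta),\qquad I(A;Y_{v+u})\le I(A';Y_v)+(\delta^2/u)\,I(A;\beta).$$

**Proof.** Put $I_0=I(A;\beta)$. The pairs $(A',W)$ and $(A,W)$ have the same law, and $A'$ depends on $(\beta,Z_0)$ only through $W$. Hence
$$I(A';\beta)+I(A';Z_0\mid\beta)=I(A';W)=I(A;W)\le I_0.$$
This proves the first claim. It also lets us apply (F3) conditionally on $(\beta,A')$. We obtain $Z_1\sim\gamma$, independent of $(\beta,A')$ and coupled to $Z_0$, with $E\|Z_0-Z_1\|^2\le2I_0$. Set
$$\xi=W+\sqrt{v-\delta^2}\,Z_2,\qquad \xi'=X\beta+\delta Z_1+\sqrt{v-\delta^2}\,Z_2.$$
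Then $(A',\xi+\sqrt u\,Z_3)$ has the law of $(A,Y_{v+u})$, and $(A',\xi')$ has the law of $(A',Y_v)$.

Let
$$f(j,x)=\frac{P(A=j\mid Y_{v+u}=x)}{P(A=j)},\qquad \bar f(j,x)=Ef(j,x+\sqrt u\,Z).$$
By (F2) for two Gaussian laws,
$$E\log f(j,x+\sqrt u\,Z)\le\log\bar f(j,x')+\|x-x'\|^2/(2u).$$
Substituting $(A',\xi,\xi')$ and averaging gives
$$I(A;Y_{v+u})\le E\log\bar f(A',\xi')+\delta^2I_0/u.$$
Since $\sum_jP(A=j)\bar f(j,x)=1$ for every $x$, the function $\bar f$ has mean 1 under the product of the laws of $A'$ and $\xi'$. A second use of (F2) gives $E\log\bar f(A',\xi')\le I(A';Y_v)$. $\square$

**Proof of Theorem 2.** Since $\rho_0=0$, we have $E\Delta_0(\nu_0)=I(\beta;Y_{1/2}\mid A_0)$. Also,
$$E\|Y_{1/2}-A_0\|^2\le n(\sqrt{3/2}+1/2)^2\le3n.$$
The Gaussian maximum entropy bound therefore gives $E\Delta_0(\nu_0)\le(n/2)\log6\le n$.

By data processing, $\Delta_k\le\Delta_{k-1}$ at every prior. We claim that, conditionally on $(A_0,\dots,A_{k-1})$,
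$$E\Delta_k(\nu_k)\le\Delta_{k-1}(\nu_{k-1})/2.\tag{7}$$
This is immediate in the first branch of Step $k$. In the second branch, apply Lemma 2 with $v=v_{k-1}$, $u=1/(2N)$ and $\delta^2=1/(8N^2)$. Since $\delta^2/u=\rho_k-\rho_{k-1}$, it gives
$$J_{v_{k-1},\rho_{k-1}}(A_k)\ge J_{v_k,\rho_k}(A)=\Delta_k(\nu_{k-1}).$$
Then (6) yields
$$E\Delta_k(\nu_k)\le E\Delta_{k-1}(\nu_k)\le\Delta_{k-1}(\nu_{k-1})-\Delta_k(\nu_{k-1}),$$
and (7) follows from the condition defining this branch. Thus $E\Delta_N(\nu_N)\le n2^{-N}$.

Finally, under $\nu_N$, take $A$ attaining $\Delta_{1,1/2}(\nu_N)$. As $\Delta_N=\Delta_{1,1/4}$,
$$0\le J_{1,1/2}(A)\le\Delta_N(\nu_N)-I(A;\beta)/4.$$
So some value of $A$ has a conditional law $\mu$ with $D(\mu\|\nu_N)\le4\Delta_N(\nu_N)$. This law is a cloud by (6) and Lemma 1. The inequalities of Pinsker and Jensen complete the proof. $\square$

**Proof of Theorem 1, upper bound.** We first show that every cloud $\mu$ in $\mathscr B_s$ satisfies
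$$E_\mu|L-E_\mu L|\le12\,\omega(2s).\tag{8}$$
Let $\zeta=\operatorname{sgn}(L-E_\mu L)$, and let $\mu'$ have density $1+(\zeta-E_\mu\zeta)/4$ with respect to $\mu$. Take independent $\beta\sim\mu$ and $\beta'\sim\mu'$. By (F4), $C_P(X\beta'+Z)\le6$.

For $h=(\beta'-\beta)/3$, the vector $Xh+Z$ has the law of
$$\{(X\beta'+Z_1)-(X\beta+Z_2)+\sqrt7\,Z_3\}/3.$$
Its Poincaré constant is at most $(6+2+7)/9<2$, so $h$ is a cloud in $\mathscr B_{2s}$. The Poincaré inequality for linear functions gives $\operatorname{Cov}_\mu(X\beta)\preceq I_n$, and hence $\|EXh\|\le1$. Since $Ea^Th=E_\mu|L-E_\mu L|/12$, (8) follows.

Now consider the model with noise level $1/(3N^{3/2})$, and any finitely supported prior on $\mathscr B_s$. Let $\mu$ be as in Theorem 2 and put $T=E_\mu L$. Our choice of $N$ makes the expected total variation error at most $1/8$. By (8) and Markov's inequality,
$$P\{|T-L|>96\,\omega(2s)\}\le1/8+1/8.$$
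Apply (F1) and rescale to unit noise. $\square$

The lower bound moves a sum of $m$ independent clouds along a path on which its cumulants of orders $2,\dots,m$ stay fixed.

**Lemma 3.** *For even $m\ge4$ and $t_0=1/(16m^2)$, there is a smooth path $\lambda:[0,t_0]\to[-1/2,1/2]^m$ with $|\dot\lambda_i|\le2$ and*
$$\sum_i\dot\lambda_i=1,\qquad \sum_i\dot\lambda_i\lambda_i^j=0\quad(1\le j\le m-1).\tag{9}$$

**Proof.** Start from $\lambda_i(0)=\{i-(m+1)/2\}/m$ and solve
$$\dot\lambda_i=\prod_{j\ne i}\frac{\lambda_j}{\lambda_j-\lambda_i}.$$
The right sides are the Lagrange interpolation weights at zero, so (9) holds. At $t=0$, with $m=2k$, their absolute values are at most
$$2k\binom{2k}{k}^216^{-k}\le\frac{2k}{2k+1}<1.$$
While each $\lambda_i$ is within $1/(8m^2)$ of its initial value, each numerator and denominator changes by a relative amount at most $1/(4m)$. Hence
$$|\dot\lambda_i|\le\{(4m+1)/(4m-1)\}^{m-1}<2.$$
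The solution therefore stays in this box up to time $t_0$. $\square$

**Lemma 4.** *Let $V\in\mathbb R^n$ be square integrable with $C_P(V)\le2$. There are nonrandom tensors $K_0=EV,K_1,\dots,K_{m-1}$, and a tensor-valued function $\psi_m$ with $E\|\psi_m(V)\|^2\le2^{m+1}n$, such that*
$$E\langle f(V),V\rangle=\sum_{j=0}^{m-1}\langle E\nabla^jf(V),K_j\rangle+E\langle\nabla^mf(V),\psi_m(V)\rangle$$
*for every smooth $f:\mathbb R^n\to\mathbb R^n$ whose derivatives of orders $0,\dots,m$ are square integrable.*

**Proof.** Let $\phi$ be scalar, centered and square integrable. By the Poincaré inequality, $\nabla f\mapsto E(f\phi)$ is a bounded functional on gradients of scalar functions, with squared norm at most $2E\phi^2$. The Riesz theorem gives $\psi$ with
$$E(f\phi)=E\langle\nabla f,\psi\rangle,\qquad E\|\psi\|^2\le2E\phi^2.$$
Start with $\psi_0(V)=V$. Put $K_j=E\psi_j$, and obtain $\psi_{j+1}$ by applying this construction to each entry of $\psi_j-K_j$. The identity follows by induction. The bound follows from $E\|V-EV\|^2\le2n$. $\square$

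**Proof of Theorem 1, lower bound.** Let $T$ have root mean squared error at most $R<\infty$ on $\mathscr B_{ms}$. By Jensen's inequality we may take $T$ nonrandomized. Let $h$ be feasible in (2), let $h_1,\dots,h_m$ be independent copies, and put $V_i=Xh_i+Z_i$. With $\eta=1/(4\sqrt m)$ and the path of Lemma 3, set
$$\beta(t)=\eta\sum_i\lambda_i(t)h_i\in\mathscr B_{ms},\qquad S_t=\eta\sum_i\lambda_i(t)V_i.$$
The Gaussian part of $S_t$ has variance $\eta^2\sum_i\lambda_i^2\le1/64$, which is constant in $t$ by (9). Write this variance as $1-\varsigma^2$, and define
$$F(x)=ET(x+\varsigma Z),\qquad \Psi(t)=EF(S_t).$$
Given $\beta(t)$, the vector $S_t+\varsigma Z$ follows the regression model with unit noise. Hence $|\Psi(t)-Ea^T\beta(t)|\le R$, and (9) gives
$$\Psi(t_0)-\Psi(0)\ge\eta t_0\,Ea^Th-2R.\tag{10}$$

We next bound $\Psi'$. Since $T\in L^2(\gamma)$, the Cauchy–Schwarz inequality shows that $F$ and its derivatives are $O(e^{\|x\|^2})$. As $S_t$ is a bounded vector plus Gaussian noise of variance at most $1/64$, this justifies differentiation under the expectation and the use of Lemma 4.

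Bessel's inequality for the Hermite expansion gives
$$\varsigma^{2j}\|\nabla^jF(x)\|^2/j!\le E\{T(x+\varsigma Z)-l\}^2$$
for all $j\ge1$ and real $l$. Taking $x=S_t$ and $l=a^T\beta(t)$, and averaging, we obtain
$$E\|\nabla^jF(S_t)\|^2\le2^jj!\,R^2.\tag{11}$$

We have $\Psi'(t)=\eta\sum_i\dot\lambda_iE\langle\nabla F(S_t),V_i\rangle$. Apply Lemma 4 to $V_i$, conditionally on the other summands:
$$E\langle\nabla F(S_t),V_i\rangle=\sum_{j=0}^{m-1}(\eta\lambda_i)^j\langle E\nabla^{j+1}F(S_t),K_j\rangle+(\eta\lambda_i)^mE\langle\nabla^{m+1}F(S_t),\psi_m(V_i)\rangle.$$
The inner products in the sum do not depend on $i$. By (9), the terms with $1\le j\le m-1$ therefore cancel in $\Psi'$. By (11) and $(m+1)!\le2m^m$, the last term has absolute value at most
$$(\eta/2)^m\,2^{m+1}\sqrt{n(m+1)!}\;R\le2\sqrt{2n}\,4^{-m}R.$$
Since $\|K_0\|=\|EXh\|\le1$ and $\sum_i|\dot\lambda_i|\le2m$,
$$|\Psi'(t)|\le\eta R\,(\sqrt2+4m\sqrt{2n}\,4^{-m})\le3\eta R.$$
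Together with (10), this gives $Ea^Th\le(128m^{5/2}+3)R\le129m^{5/2}R$. $\square$

**Proof of Theorem 3.** The first inequality follows from Section 2.1 and Proposition 1, and the last from Theorem 1. We prove the middle one.

*Step 1: a sub-Gaussian prior.* Let $P_S$ be the projection onto the span of the columns indexed by $S$. By chi-square tail bounds and a union bound, for some $d_*=Cd$, the set
$$\mathscr C_0=\{u:\|P_Su\|^2\le d_*\text{ for all }|S|\le2s\}$$
has Gaussian measure at least $0.975$. Fix $0<t<\ell(s)$ and put
$$\mathscr U=\{Xh:\ h\in\mathscr B_{2s},\ a^Th=t,\ \|Xh\|^2\le d_*\}.$$
This set is compact, being a finite union of affine spaces intersected with a ball. By the definition of $\ell(s)$, it meets every admissible subset of $\mathscr C_0$.

Let $f$ be a finite convex combination of the functions $u\mapsto\cosh(z^Tu)e^{-\|z\|^2/2}$. It is convex and even, with Gaussian mean 1. Thus $\mathscr C_0\cap\{f\le40\}$ is admissible, and $\min_{\mathscr U}f\le40$. By Sion's minimax theorem, one probability measure on $\mathscr U$ gives all these functions mean at most 40. They are uniformly Lipschitz on $\mathscr U$, so a finitely supported measure achieves the bound 50.

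We obtain a finitely supported law $\nu$ for $h\in\mathscr B_{2s}$ such that $a^Th=t$ and $U=Xh$ satisfies
$$\|U\|^2\le d_*,\qquad Ee^{z^TU}\le e^{5+\|z\|^2/2}\quad\text{for all }z.$$
Using (F2) with $z=E_\mu U$ gives
$$\|E_\mu U\|^2\le2\{5+D(\mu\|\nu)\}\quad\text{for all }\mu\ll\nu.\tag{12}$$

*Step 2: extracting a cloud.* Let $\lambda=\min\{40^{-1/2},(8d_*)^{-1/6}\}$ and $Y=\lambda U+Z$. Take $A$ attaining $\Delta_{1,1/2}$ for the law of $\lambda h$, and put $I_0=I(A;h)$. Optimality gives $I_0\le2I(A;Y)$.

Given $A$, the log density of $Y$ relative to $\gamma$ has gradient $\lambda E(U\mid A,Y)$. Also,
$$I(A,Y;h)\le I_0+I(Y;h)\le I_0+\lambda^2d_*/2.$$
Hence (F3) and (12) give
$$I(A;Y)\le E\,D(P_{Y\mid A}\|\gamma)\le\frac{\lambda^2}2E\|E(U\mid A,Y)\|^2\le\lambda^2(5+I_0+\lambda^2d_*/2).$$
Since $\lambda^2\le1/4$, it follows that $5+I_0\le10+2\lambda^4d_*$.

Choose a value of $A$ whose conditional law $\mu$ has $D(\mu\|\nu)\le I_0$. Under $\mu$, the vector $\lambda h$ is a cloud by (6) and Lemma 1. By (12),
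$$\|E_\mu\lambda U\|^2\le20\lambda^2+4\lambda^6d_*\le1.$$
Therefore $\omega(2s)\ge\lambda t$. Let $t\uparrow\ell(s)$. $\square$

**Proof of Theorem 4.** We show that $R(Ms)\le g^{-1+o(1)}$, while $\ell(s)$ and the one-step error are at least $c/q=g^{-o(1)}$. The values of $n$ in Section 4 then give the two exponents.

*Step 1: screening.* Suppose that, in (4):

- at least $3G/4$ units have $\|b_i\|\le1$;
- $\sum_i\|b_i\|_0\le kG$;
- at most $G/g$ units have $\|b_i\|_0>B/2$.

With probability tending to one, uniformly in the parameter, all $i$ satisfy
$$\big|\|\varepsilon_i\|^2-B\big|\le\tau/2,\qquad |\varepsilon_i^TQb_i|\le2\sqrt{\log G}\,\|Qb_i\|.$$
On this event and for large $g$, every unit with $\|b_i\|\le1$ is retained, and every retained unit has $\|Qb_i\|^2\le2\tau$.

If $\|b_i\|_0\le B/2$, then $\|b_i\|^2\le2\|Qb_i\|^2$. A retained unit of this kind thus has $|\mathbf 1^Tb_i|\le2\sqrt{\tau\|b_i\|_0}$. By Jensen's inequality, in both designs,
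$$\frac1G\sum_{i\text{ retained}}\min\{1,|\mathbf 1^Tb_i|/k\}\le\frac1g+2\sqrt{\tau/k}=g^{-1+o(1)}.$$

Now condition on the $u_i$. The empirical distribution function of the retained $w_i-\theta$ has mean within $g^{-1+o(1)}$ of the standard normal distribution function. Its standard deviation at each point is $O(1/g)$. By Chebyshev's inequality, the median is within $g^{-1+o(1)}$ of $\theta$ with probability tending to one.

*Step 2: the two designs.* In design (i), a vector in $\mathscr B_M$ produces at most $G/16$ nonzero blocks. It produces at most $kG/16$ nonzero entries in all, and at most $Mk=B/2$ in each block. So Step 1 applies.

In design (ii), let $\beta^0$ be a least squares fit over $\mathscr B_{Ms}$ to the additional rows only. Put $h=\beta-\beta^0$, which has at most $2Ms=kG/4$ nonzero entries. With probability tending to one, the noise in the additional rows has norm at most $2\sqrt{Gk}$, so those rows of $Xh$ have norm at most $4\sqrt{Gk}$.

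At least $3G/4$ units of $h$ have at most $k$ nonzero entries, and by (5) each of these has norm at most 1. At most $G/(2g)$ units have more than $B/2$ nonzero entries. Since $\beta^0$ is independent of the noise in (4), Step 1 applies conditionally to $y-X\beta^0$. We add $\beta_1^0$ to the resulting estimate.

In both designs, Proposition 1 now gives $R(Ms)\le g^{-1+o(1)}$. The submodel in which only $\theta$ varies shows that $R(Ms)>0$.

*Step 3: convex events.* Let $\xi$ be the coefficient vector of a uniformly random pattern. Then $X\xi$ is the sum of two vectors, one in the rows $w_i$ and one in the rows $u_i$. Up to sign, the first has the form $\sum_j(e_{J_j}-Ee_{J_j})$, where the $J_j$ are independent and uniform on disjoint sets of coordinates. The second has the same form conditionally on the active units.

Let $\|\cdot\|_*$ be any seminorm, and let $\zeta_j$ be independent random signs. Symmetrization and Jensen's inequality give
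$$E\Big\|\sum_j(e_{J_j}-Ee_{J_j})\Big\|_*\le2E\Big\|\sum_j\zeta_je_{J_j}\Big\|_*\le\sqrt{2\pi}\,E\|Z\|_*.$$
Consequently,
$$E\|X\xi\|_*\le2\sqrt{2\pi}\,E\|Z\|_*.\tag{13}$$
For the gauge of an admissible $\mathscr C$, Fernique's inequality gives $E\|Z\|_*\le C$. Some pattern therefore has $cX\xi\in\mathscr C$. Since $\xi_1=1/q$, we conclude that $\ell(s)\ge c/q$.

*Step 4: one-step estimators.* Let $\widehat\beta$ vanish on $2\mathscr C$. By (13), there is a numerical $c_0\in(0,1]$ with $P(c_0X\xi\in\mathscr C)\ge0.95$. Take $\beta=c_0\xi$, so that the target is $\theta=c_0/q$. With probability at least $0.9$, we have $y\in2\mathscr C$, and then $T=z^Ty$.

If $\|z\|\le\theta/50$, then (13) gives $E|z^Ty|\le5\|z\|$, so $P(|z^Ty|\ge\theta/2)\le1/5$. If $\|z\|>\theta/50$, the bound on the Gaussian density gives $P(|z^Ty-\theta|\le\theta/200)\le1/5$. In either case,
$$P(|T-\theta|>\theta/200)\ge0.7.$$
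This holds on average over patterns, and hence for at least one of them. $\square$

## References

[AGKN13] V. Anantharam, A. Gohari, S. Kamath and C. Nair, *On maximal correlation, hypercontractivity, and the data processing inequality studied by Erkip and Cover*, arXiv:1304.6133.

[AKK20] T. Armstrong, M. Kolesár and S. Kwon, *Bias-aware inference in regularized regression models*, arXiv:2012.14823.

[BGL14] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BZ22] P. Bellec and C.-H. Zhang, *De-biasing the lasso with degrees-of-freedom adjustment*, Bernoulli 28 (2022).

[CCT17] O. Collier, L. Comminges and A. Tsybakov, *Minimax estimation of linear and quadratic functionals on sparsity classes*, Ann. Statist. 45 (2017).

[CFP19] T. Courtade, M. Fathi and A. Pananjady, *Existence of Stein kernels under a spectral gap, and discrepancy bounds*, Ann. Inst. H. Poincaré Probab. Statist. 55 (2019).

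[CG17] T. T. Cai and Z. Guo, *Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity*, Ann. Statist. 45 (2017).

[CL04] T. T. Cai and M. Low, *Minimax estimation of linear functionals over nonconvex parameter spaces*, Ann. Statist. 32 (2004).

[DL91] D. Donoho and R. Liu, *Geometrizing rates of convergence, III*, Ann. Statist. 19 (1991).

[Don94] D. Donoho, *Statistical estimation and optimal recovery*, Ann. Statist. 22 (1994).

[Eld20] R. Eldan, *Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation*, Probab. Theory Related Fields 176 (2020).

[EM22] A. El Alaoui and A. Montanari, *An information-theoretic view of stochastic localization*, IEEE Trans. Inform. Theory 68 (2022).

[Fat21] M. Fathi, *Higher-order Stein kernels for Gaussian approximation*, Studia Math. 256 (2021).

[JM14] A. Javanmard and A. Montanari, *Confidence intervals and hypothesis testing for high-dimensional regression*, J. Mach. Learn. Res. 15 (2014).

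[JM18] A. Javanmard and A. Montanari, *Debiasing the Lasso: optimal sample size for Gaussian designs*, Ann. Statist. 46 (2018).

[JN26] A. Juditsky and A. Nemirovski, *Recovering linear images of sparse signals from indirect observations*, arXiv:2609.06182.

[KG24] S. Kotekal and C. Gao, *Optimal estimation of the null distribution in large-scale inference*, arXiv:2401.06350.

[KO24] B. Klartag and O. Ordentlich, *The strong data processing inequality under the heat flow*, arXiv:2406.03427.

[LC86] L. Le Cam, *Asymptotic Methods in Statistical Decision Theory*, Springer, 1986.

[LNS99] O. Lepski, A. Nemirovski and V. Spokoiny, *On estimation of the $L_r$ norm of a regression function*, Probab. Theory Related Fields 113 (1999).

[Mei15] N. Meinshausen, *Group bound: confidence intervals for groups of variables in sparse high dimensional regression without assumptions on the design*, J. R. Stat. Soc. B 77 (2015).

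[RZ16] D. Russo and J. Zou, *Controlling bias in adaptive data analysis using information theory*, AISTATS, 2016.

[Tal96] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).

[TPB99] N. Tishby, F. Pereira and W. Bialek, *The information bottleneck method*, Allerton Conference, 1999.

[vdGBRD14] S. van de Geer, P. Bühlmann, Y. Ritov and R. Dezeure, *On asymptotically optimal confidence regions and tests for high-dimensional models*, Ann. Statist. 42 (2014).

[XH25] J. Xie and D. Huang, *Minimax and adaptive estimation of general linear functionals under sparsity*, arXiv:2509.25595.

[XH26] J. Xie and D. Huang, *Linear functional testing with general loadings in sparse regression: separation rates and computational barriers*, arXiv:2605.21360.

[ZZ14] C.-H. Zhang and S. S. Zhang, *Confidence intervals for low dimensional parameters in high dimensional linear models*, J. R. Stat. Soc. B 76 (2014); arXiv:1110.2563.
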